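\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Garland's Technique for Buildings and the Threshold for Property (T) in Kac--Moody Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Garland's technique gives Kazhdan's property (T) for a $2$-spherical Kac--Moody group over $\F_q$, provided that $q$ is large in terms of the rank. We show that this proviso is necessary, and find the exact bound: for $n\geq4$, all such groups of rank $n$ have property (T) if and only if $q\geq 3(n-1)^2-2$. For many buildings, including all $2$-spherical ones of hyperbolic type or of rank at most five, property (T) fails as soon as Garland's inequality does. In particular, the critical value of the Grassmannian trickling down of \cite{KT} is a true threshold for property (T).

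The main tool is a local to global theorem for the signature of a Hermitian form on a poset. It also shows that every unitary module over the Hecke algebra of a building comes from a unitary representation of the automorphism group. For $p$-adic groups this is a theorem of Barbasch and Moy \cite{BM1,BM2}.
\end{abstract}

\section{Introduction}

A local to global argument needs the links to expand well enough. When they do not, is it only the argument that fails, or also the conclusion? For Garland's vanishing theorem \cite{G} it is only the argument. Garland needed a large residue field, and Casselman \cite{Ca} removed this assumption using representation theory.

Kac--Moody groups over finite fields also act on buildings, but there Casselman's tools are not available. Dymara and Januszkiewicz \cite{DJ} proved that a $2$-spherical Kac--Moody group over $\F_q$ has property (T) once $q$ is exponentially large in the rank. The criteria of Ershov and Jaikin-Zapirain \cite{EJ} and of Kassabov \cite{K} reduce this to a quadratic bound; see \cite{GO,Ma} for higher degrees. On the other hand, the affine groups need no bound, and every $2$-spherical group is finitely presented already for $q\geq4$ \cite{AM}. Failures of property (T) were known for some polygonal complexes with very small links \cite{Sw}. As far as we know, the following problem has remained open.
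\begin{quote}
\emph{Does every $2$-spherical Kac--Moody group over $\F_q$ have property (T), for $q$ larger than an absolute constant? If not, how large must $q$ be?}
\end{quote}
We answer the first question in the negative, and the second one exactly.

Our approach resembles the program of Kaufman and Tessler \cite{KT}. They extend Garland's technique to general posets by isolating, for each global statement, a localization property which reduces it to the links. We localize on the poset of finite residues of a building, twice. The usual localization gives Garland's inequality. The case of equality in it prescribes the inner products of a family of vectors, and it remains to prove that such vectors exist. This is a statement about the signature of an infinite matrix, and a new localization property reduces it to the links as well.

\subsection{Buildings; links and the cosine matrix}
Exact definitions appear in Section \ref{sec:prelim}. Let $\Delta$ be a locally finite regular building of type $(W,S)$ and rank $n=|S|$. Its finite residues, ordered by reverse inclusion, form a poset whose maximal elements are the chambers. The building is \emph{$2$-spherical} if all residues of rank two are finite. A residue of type $\{s,t\}$ is then the edge set of a finite bipartite graph, a generalized polygon. Let $\lambda_{st}$ be the second eigenvalue of the simple random walk on this graph. The \emph{cosine matrix} $C$ has entries $C_{ss}=1$ and $C_{st}=-\lambda_{st}$. We write $\kappa$ for its least eigenvalue.

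\paragraph{The simply laced case.} For a simply laced Kac--Moody group over $\F_q$, the link attached to an edge of the Dynkin diagram is the Grassmannian poset of $\F_q^3$. Hence $C=Id-\frac{\sqrt q}{q+1}A$, where $A$ is the adjacency matrix of the diagram.

\subsection{Local to global theorems for buildings}

\subsubsection{Global positivity from local positivity}
A module $V$ over the Hecke algebra of $\Delta$, with an invariant Hermitian form, induces an $\Aut(\Delta)$-invariant form on the finitely supported functions $\Delta\to V$. The \emph{index} of a form is the largest dimension of a negative definite subspace.

\begin{thm}[Informal, see Theorem \ref{thm:index} and Lemma \ref{lem:buildingGL}]
If the induced form has the same finite index $k$ on every link, then it has index $k$ on the whole building.
\end{thm}

\paragraph{Implications for unitary representations.} The case $k=0$ shows that every unitary Hecke module induces a unitary representation (Corollary \ref{cor:BM}). For $p$-adic groups this is due to Barbasch and Moy \cite{BM1,BM2}, with a generalization by Ciubotaru \cite{Ci}. Their proofs use the representation theory of these groups, while ours is elementary and applies to every type $(W,S)$. It also extends a theorem of Bo\.zejko and Speicher \cite{BS} from amenable Coxeter groups to all finitely generated ones (Corollary \ref{cor:BS}).

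\subsubsection{Garland's inequality is exact}
\begin{thm}[Informal, see Theorem \ref{thm:main}]
Let $\Delta$ be thick and $2$-spherical, and suppose that $C$ has at most one negative eigenvalue. A closed, unimodular, cocompact group of automorphisms of $\Delta$ has property (T) if and only if $\kappa>0$. In that case the optimal spectral gap is exactly $\kappa$.
\end{thm}

That $\kappa>0$ suffices is known \cite{K,GO}. The converse and the exact value of the gap are the new parts. The assumption on $C$ holds in rank at most five, in hyperbolic type, and for complete diagrams with equal links. When $C$ has two or more negative eigenvalues we do not decide whether property (T) holds.

\paragraph{Implications for trickling down.} The Grassmannian trickling down of \cite{KT}, which generalizes \cite{O}, is governed by the map $\mu\mapsto\frac{\mu}{q(1-\mu)}$ and its repulsive fixed point $\frac{q-1}{q}$. Theorem \ref{thm:tail} shows that, for Dynkin diagrams with a long tail, this fixed point separates the groups with property (T) from those without it.

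\subsection{The threshold for Kac--Moody groups}
\begin{thm}[See Theorem \ref{thm:KM}]
Let $n\geq4$. All $2$-spherical Kac--Moody groups of rank $n$ over $\F_q$ have property (T) if and only if $q\geq3(n-1)^2-2$. All simply laced ones have it if and only if $q\geq(n-1)^2-2$.
\end{thm}

For example, the group whose diagram is the complete graph on four vertices has property (T) exactly when $q\geq7$. For $q=5$ it is finitely presented \cite{AM} and simple modulo its center \cite{CR}, but it is not a Kazhdan group.

\subsection{Plan of the paper}
Section \ref{sec:prelim} defines the induced forms and computes their index on a link. Section \ref{sec:GL} introduces the Gate Localization property, verifies it for buildings and derives its consequences. Section \ref{sec:Garland} proves Garland's inequality, and Section \ref{sec:refl} proves its converse. Section \ref{sec:KM} treats Kac--Moody groups and trickling down.

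\section{Buildings as posets: definitions and the local computation}\label{sec:prelim}

\subsection{Buildings, residues and gates}
We refer to \cite{AB} for the basic theory. Let $(W,S)$ be a Coxeter system with $n=|S|<\infty$ and length function $\ell$. Let $m_{st}$ be the order of $st$, and put $W_J=\langle J\rangle$ for $J\subseteq S$. A building of type $(W,S)$ is a set $\Delta$ of chambers with a Weyl distance $\delta:\Delta\times\Delta\to W$. Automorphisms are required to preserve $\delta$.

A \emph{residue} of type $J$ is a set $\{d:\delta(c,d)\in W_J\}$, and an \emph{$s$-panel} is a residue of type $\{s\}$. All our buildings are \emph{locally finite and regular}: each $s$-panel has $q_s+1<\infty$ chambers. The building is \emph{thick} if all $q_s\geq2$. A type $J$, or a residue of this type, is \emph{spherical} if $W_J$ is finite.

Let $P(\Delta)$ be the poset of spherical residues, ordered by reverse inclusion. The link of $R\in P(\Delta)$ is the finite poset of residues contained in $R$.

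For every residue $R$ and chamber $d$ there is a unique chamber $g\in R$, the \emph{gate} of $d$ in $R$, such that
\begin{equation}\label{eq:gate}
\delta(c,d)=\delta(c,g)\delta(g,d),\qquad \ell(\delta(c,d))=\ell(\delta(c,g))+\ell(\delta(g,d))\qquad\text{for all }c\in R.
\end{equation}

\subsection{Hecke modules and induced forms}
Vector spaces are real or complex. Hermitian forms may be degenerate or indefinite, and $\ind$ denotes the index. The index is not changed by pulling a form back along a surjection, or by adding a positive semidefinite orthogonal summand.

\begin{definition}
A \emph{braid module} is a space $V$ with a Hermitian form and self adjoint operators $(t_s)_{s\in S}$, such that $t_st_tt_s\cdots=t_tt_st_t\cdots$, with $m_{st}$ factors on each side, whenever $m_{st}<\infty$. It is a \emph{Hecke module} if in addition
\begin{equation}\label{eq:quad}
q_st_s^2=(q_s-1)t_s+1\qquad\text{for all }s\in S.
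\end{equation}
It is \emph{unitary} if the form makes $V$ a Hilbert space.
\end{definition}

For a reduced word $w=s_1\cdots s_l$ put $t_w=t_{s_1}\cdots t_{s_l}$. By the braid relations this depends only on $w$. The adjoint of $t_w$ is $t_{w^{-1}}$, and $t_{uw}=t_ut_w$ whenever $\ell(uw)=\ell(u)+\ell(w)$.

The same relations hold for the averaging operators on functions on $\Delta$,
\[(t_wf)(c)=\frac1{q_w}\sum_{d:\,\delta(c,d)=w}f(d),\]
where $q_w=q_{s_1}\cdots q_{s_l}$ is the number of terms. Let $\cH_J$ be the real algebra with generators $t_s$, $s\in J$, subject to the braid relations and \eqref{eq:quad}. It is spanned by the $t_w$, $w\in W_J$. On a residue of type $J$ the corresponding averaging operators are linearly independent, so $\cH_J$ acts faithfully there. The \emph{Hecke algebra} is $\cH_S$. Put
\[h_s=\frac{q_s}{q_s+1}(1-t_s),\qquad L=\sum_{s\in S}h_s.\]
On functions, $h_s$ subtracts the average over the $s$-panel, and $1-\frac1nL$ is a Markov operator.

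For $\Omega\subseteq\Delta$ let $\cF(\Omega,V)$ be the space of finitely supported functions $\Omega\to V$. Write $[c,v]$ for the function with value $v$ at $c$ and $0$ elsewhere. If $V$ is a braid module, the \emph{induced form} on $\cF(\Delta,V)$ is
\[\langle[c,u],[d,v]\rangle=\langle u,t_{\delta(c,d)}v\rangle.\]
It is Hermitian, and invariant under the action $\gamma[c,v]=[\gamma c,v]$ of $\Aut(\Delta)$.

\begin{lemma}\label{lem:average}
Let $V$ be a Hecke module, and let $\varphi_v(d)$ be the class of $[d,v]$ modulo the radical of the induced form. Then $t_w\varphi_v=\varphi_{t_wv}$ for all $w$. In particular $L\varphi_v=\varphi_{Lv}$.
\end{lemma}
\begin{proof}
It suffices to treat $w=s$. Pairing with $[c,u]$, we must show that
\[\frac1{q_s}\sum_{d':\,\delta(d,d')=s}t_{\delta(c,d')}=t_{\delta(c,d)}t_s.\]
Let $g$ be the gate of $c$ in the $s$-panel of $d$, and put $x=\delta(c,g)$. If $d=g$, both sides equal $t_xt_s$. Otherwise the left side is $t_x(1+(q_s-1)t_s)/q_s$ and the right side is $t_xt_s^2$. These agree by \eqref{eq:quad}.
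\end{proof}

\subsection{The induced form on a link}
\begin{lemma}\label{lem:local}
Let $V$ be a Hecke module and $R$ a spherical residue of type $J$. Suppose that $V=V'\oplus V''$ is an orthogonal sum of $\cH_J$-submodules, that $V'$ is positive semidefinite, and that $t_s=1$ on $V''$ for all $s\in J$. Then $\ind\cF(R,V)=\ind V$.
\end{lemma}
\begin{proof}
The space $\cF(R,V)$ is the orthogonal sum of $\cF(R,V')$ and $\cF(R,V'')$. The form on the second summand is pulled back from $V''$ by $\sum_c[c,v_c]\mapsto\sum_cv_c$, so its index is $\ind V''=\ind V$. It remains to show that $\cF(R,V')$ is positive semidefinite.

View $\cH_J$ as an algebra of real $R\times R$ matrices, closed under the transpose $a\mapsto a^*$. An entry $b(d,c)$ of $b\in\cH_J$ depends only on $\delta(c,d)$. Hence $\tr(t_{\delta(c,d)}b)=|R|\,b(d,c)$, and for any family $(a_c)_{c\in R}$ in $\cH_J$,
\[\sum_{c,d\in R}\tr(a_c^*t_{\delta(c,d)}a_d)=|R|\sum_{c,d\in R}(a_da_c^*)(d,c)=|R|\sum_{x\in R}\Big(\sum_{c\in R}a_c(c,x)\Big)^2\geq0.\]
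So the self adjoint matrix $K=(t_{\delta(c,d)})_{c,d\in R}$, with entries in $\cH_J$, is positive semidefinite on $(\cH_J)^R$ with the trace inner product. Matrices over $\cH_J$ act faithfully on this space. Thus $K=Y^2$, where $Y$ is a real polynomial in $K$. Now let $K$ act on $(V')^R$, with the direct sum form $(\cdot,\cdot)$. The induced form is $\langle\xi,\xi\rangle=(\xi,K\xi)=(Y\xi,Y\xi)\geq0$.
\end{proof}

\section{The Gate Localization Property and its consequences}\label{sec:GL}
We first state the property for a general poset, then verify it for buildings, and then use it.

\subsection{The Gate Localization property}
Let $P$ be a poset and $\Delta$ its set of maximal elements. For $x\in P$ put $\Delta_x=\{c\in\Delta:c\geq x\}$. Fix a vector space $V$ and a Hermitian form on $\cF(\Delta,V)$, and write $\cF(\Omega)$ for $\cF(\Omega,V)$.

\begin{definition}
The form has \emph{Property GL} if there is a finite or infinite sequence $x_0,x_1,\ldots$ in $P$ such that the sets $\Omega_i=\Delta_{x_0}\cup\dots\cup\Delta_{x_i}$ satisfy the following.
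\begin{enumerate}
\item\textbf{GL.1 } The union of the $\Omega_i$ is $\Delta$, and $\Omega_{i-1}\cap\Delta_{x_i}\neq\emptyset$ for all $i\geq1$.
\item\textbf{GL.2 } For $i\geq1$, every $\xi\in\cF(\Omega_{i-1})$ has a \emph{localization} $\xi_{x_i}\in\cF(\Omega_{i-1}\cap\Delta_{x_i})$, such that $\xi-\xi_{x_i}$ is orthogonal to $\cF(\Delta_{x_i})$.
\end{enumerate}
\end{definition}

For a building we obtain the sequence from the Davis realization $X$. Filtrations by the distance from a point are a familiar tool, see for example \cite{BeS}. We use the following standard facts (\cite[Chapters 12 and 18]{D}, \cite[Chapter 12]{AB}).
\begin{itemize}
\item $X$ is a proper CAT(0) space. It is a locally finite union of compact sets $K_c$, $c\in\Delta$, and for each $p\in X$ the set $R(p)=\{c:p\in K_c\}$ is a spherical residue.
\item For an apartment $A$, the set $X_A=\bigcup_{c\in A}K_c$ is convex, and the reflections of $A$ act on it by isometries. For a root (half apartment) $\alpha\subset A$, the frontier in $X_A$ of the closed set $X_\alpha=\bigcup_{c\in\alpha}K_c$ is fixed by the reflection of $\alpha$, which exchanges $X_\alpha$ and $X_{A\setminus\alpha}$.
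\end{itemize}
It follows that $X_\alpha$ is convex. Indeed, a geodesic with both ends on the frontier is fixed by the reflection, by uniqueness of geodesics, and so it lies in $X_\alpha$.

\begin{lemma}\label{lem:direction}
Let $p\in X$ and $p'\in K_d$ with $p'\neq p$, and let $g$ be the gate of $d$ in $R(p)$. Then an initial segment of the geodesic from $p$ to $p'$ lies in $K_g$.
\end{lemma}
\begin{proof}
Let $J$ be the type of $R(p)$. Choose an apartment $A$ containing $g$ and $d$, and identify it with $W$ so that $g=1$. Then $R(p)\cap A=W_J$, and the geodesic lies in $X_A$. For $s\in J$, the root $\alpha_s=\{u:\ell(su)>\ell(u)\}$ contains $g$. It also contains $d$, by \eqref{eq:gate} with $c=s$. So the geodesic lies in $X_{\alpha_s}$ for every $s\in J$.

If a point $y$ of the geodesic is close enough to $p$, then $R(y)\subseteq R(p)$, by local finiteness. Write $R(y)\cap A=wW_I$, where $w\in W_J$ is the shortest element of the coset. Suppose that $w\neq1$, and take $s\in J$ with $\ell(sw)<\ell(w)$. For $u\in W_I$,
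\[\ell(swu)\leq\ell(sw)+\ell(u)<\ell(w)+\ell(u)=\ell(wu).\]
Thus no chamber of $\alpha_s$ belongs to $R(y)$, contradicting $y\in X_{\alpha_s}$. Hence $w=1$, that is, $y\in K_g$.
\end{proof}

\begin{lemma}\label{lem:buildingGL}
For every braid module $V$, the induced form has Property GL with respect to $P(\Delta)$.
\end{lemma}
\begin{proof}
Fix $o\in X$ and put $r(c)=\dist(o,K_c)$. A ball meets only finitely many $K_c$, so we can list the chambers as $c_0,c_1,\ldots$ with $r(c_i)$ non decreasing. Choose $p_i\in K_{c_i}$ with $\dist(o,p_i)=r(c_i)$. Our sequence is $R_i=R(p_i)$. Since $c_i\in R_i$, the sets $\Omega_i=R_0\cup\dots\cup R_i$ exhaust $\Delta$.

We claim that \emph{the gate $g$ in $R_i$ of any $d\in\Omega_{i-1}$ belongs to $\Omega_{i-1}$}. There is $j<i$ with $p_j\in K_d$. If $p_j=p_i$, then $d\in R_i$ and $g=d$. Otherwise let $\sigma:[0,1]\to X$ be the geodesic from $p_i$ to $p_j$. For $0<\tau<1$ the CAT(0) inequality gives
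\[\dist(o,\sigma(\tau))^2\leq(1-\tau)r(c_i)^2+\tau\, r(c_j)^2-\tau(1-\tau)\dist(p_i,p_j)^2<r(c_i)^2.\]
By Lemma \ref{lem:direction}, $\sigma(\tau)\in K_g$ for small $\tau$. So $r(g)<r(c_i)$, and $g=c_l$ for some $l<i$. This proves the claim, and with it GL.1.

For GL.2, define the localization of $[d,v]$ to be $[g,t_{\delta(g,d)}v]$, and extend linearly. By the claim it is supported on $\Omega_{i-1}\cap R_i$. By \eqref{eq:gate}, $t_{\delta(c,d)}=t_{\delta(c,g)}t_{\delta(g,d)}$ for $c\in R_i$. So $[d,v]$ and its localization have the same product with every $[c,u]$, $c\in R_i$.
\end{proof}

\subsection{A local to global theorem for the index}
The gluing step below is a variant, for indefinite forms, of the Markov product of positive definite kernels \cite{Bo}.

\begin{thm}\label{thm:index}
Suppose that the form has Property GL, and that $\ind\cF(\Delta_x)=k<\infty$ for every $x\in P$, including the maximal elements. Then $\ind\cF(\Delta)=k$.
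\end{thm}
\begin{proof}
A finite dimensional subspace of $\cF(\Delta)$ lies in some $\cF(\Omega_i)$. So it suffices to prove $\ind\cF(\Omega_i)=k$, by induction on $i$. The case $i=0$ is assumed. For $i\geq1$ put
\[Y=\{\xi\in\cF(\Omega_{i-1}):\xi\perp\cF(\Delta_{x_i})\}.\]
By GL.1 there is $c\in\Omega_{i-1}\cap\Delta_{x_i}$. Let $N\subseteq\cF(\{c\})$ be negative definite of dimension $k$. It is orthogonal to $Y$. If some $\xi\in Y$ had $\langle\xi,\xi\rangle<0$, then $N$ and $\xi$ would span a negative definite subspace of $\cF(\Omega_{i-1})$ of dimension $k+1$. Hence $Y$ is positive semidefinite.

By GL.2, every $\xi\in\cF(\Omega_{i-1})$ is the sum of $\xi-\xi_{x_i}\in Y$ and $\xi_{x_i}\in\cF(\Delta_{x_i})$. Therefore addition maps the orthogonal sum $Y\oplus\cF(\Delta_{x_i})$ onto $\cF(\Omega_i)$, preserving the forms. So $\ind\cF(\Omega_i)=\ind\cF(\Delta_{x_i})=k$.
\end{proof}

Give $\Aut(\Delta)$ its usual topology, in which chamber stabilizers are compact and open. A subgroup is \emph{Weyl transitive} if it is transitive on the pairs of chambers at each given Weyl distance.

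\begin{cor}\label{cor:BM}
Let $V$ be a unitary Hecke module. Then the induced form is positive semidefinite, and the associated Hilbert space $\widehat V$ is a continuous unitary representation of $\Aut(\Delta)$. If $G\leq\Aut(\Delta)$ is closed and Weyl transitive, and $B$ is the stabilizer in $G$ of a chamber $c$, then $\widehat V^B\cong V$ as Hecke modules.
\end{cor}
\begin{proof}
Positivity follows from Lemma \ref{lem:local} with $V''=0$, Lemma \ref{lem:buildingGL} and Theorem \ref{thm:index}. The representation is continuous because the vectors $[d,v]$ have open stabilizers.

If $\delta(c,d)=w$, then by Weyl transitivity and Lemma \ref{lem:average} the average of $[d,v]$ over $B$ is $(t_w\varphi_v)(c)=[c,t_wv]$. So $\widehat V^B=\{[c,v]:v\in V\}$, and averaging over the double coset of $w$ acts on it as $t_w$.
\end{proof}

\begin{cor}\label{cor:BS}
Let $(t_s)_{s\in S}$ be self adjoint contractions of a Hilbert space which satisfy the braid relations. Then the operator valued kernel $(u,w)\mapsto t_{u^{-1}w}$ on $W$ is positive semidefinite.
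\end{cor}
\begin{proof}
For finite $W$ this is the theorem of \cite{BS}. In general, regard $W$ as a building with $\delta(u,w)=u^{-1}w$. Its spherical residues are cosets of the finite groups $W_J$, so Lemma \ref{lem:buildingGL} and Theorem \ref{thm:index} apply with $k=0$.
\end{proof}

\section{Localization to rank two links and Garland's inequality}\label{sec:Garland}
From now on $\Delta$ is thick and $2$-spherical. The results of this section are essentially known \cite{K,GO}. We prove them since the case of equality is the source of our construction.

\subsection{The cosine matrix}
Let $R$ be a residue of type $\{s,t\}$. The operators $h_s,h_t$ are orthogonal projections of $\ell^2(R)$. Hence $\ell^2(R)$ is an orthogonal sum of invariant lines and of invariant planes, where on each plane $h_s$ and $h_t$ project onto two lines whose angle has cosine in $(0,1)$. Let $\lambda_{st}$ be the largest of these cosines, or $0$ if there are no planes. This is the eigenvalue described in the introduction. We have $\lambda_{st}=0$ if $m_{st}=2$, and otherwise, by the spectrum of a generalized polygon \cite{KS},
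\begin{equation}\label{eq:lambda}
\lambda_{st}^2=\frac{q_s+q_t+2\sqrt{q_sq_t}\cos(2\pi/m_{st})}{(q_s+1)(q_t+1)}.
\end{equation}
Recall that $C_{ss}=1$ and $C_{st}=-\lambda_{st}$. Write $C_J$ for the principal submatrix indexed by $J$.

\begin{lemma}\label{lem:compare}
If $J$ is spherical then $C_J$ is positive definite. If every component of $J$ is spherical or affine, then $C_J$ is positive semidefinite.
\end{lemma}
\begin{proof}
We have $\lambda_{st}\leq\cos(\pi/m_{st})$. For $m_{st}=3$ this holds since $q_s=q_t$ and $q_s/(q_s+1)^2\leq\frac14$. For $m_{st}\geq4$, the numerator in \eqref{eq:lambda} is at most $2\cos^2(\pi/m_{st})(q_s+q_t)$, and the denominator is at least $2(q_s+q_t)$. Hence $x^TC_Jx\geq|x|^TC^0_J|x|$, where $C^0=(-\cos(\pi/m_{st}))_{s,t}$ and $|x|$ is taken entrywise. The matrix $C_J^0$ is positive definite in the first case and positive semidefinite in the second.
\end{proof}

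\subsection{Garland's inequality}
Let $G\leq\Aut(\Delta)$ be closed and unimodular, with Haar measure $\nu$ and finitely many orbits of chambers. Let $G$ act continuously by affine isometries on a real Hilbert space $E$. Equivariant maps $f:\Delta\to E$ exist, because chamber stabilizers are compact. For such $f$, the maps $h_sf$ are equivariant for the linear part of the action. For two maps $\phi,\psi$ of this second kind put
\[\langle\phi,\psi\rangle=\sum_{c\in G\backslash\Delta}\frac{\langle\phi(c),\psi(c)\rangle}{\nu(G_c)}.\]
The weights are well defined by unimodularity. If $R$ is a spherical residue and $c\in R$, the $G_R$-orbit of $c$ has $\nu(G_R)/\nu(G_c)$ elements. This gives the basic localization identity: for spherical $J$, with $R$ running over the residues of type $J$ modulo $G$,
\begin{equation}\label{eq:loc}
\langle\phi,\psi\rangle=\sum_R\frac1{\nu(G_R)}\sum_{c\in R}\langle\phi(c),\psi(c)\rangle.
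\end{equation}
In particular each $h_s$ is an orthogonal projection for this inner product.

\begin{prop}\label{prop:garland}
Every equivariant $f:\Delta\to E$ satisfies $\|Lf\|^2\geq\kappa\sum_s\|h_sf\|^2$. If $\kappa>0$, then $G$ fixes a point of $E$.
\end{prop}
\begin{proof}
Fix $s\neq t$, apply \eqref{eq:loc} with $J=\{s,t\}$, and split each $\ell^2(R)\otimes E$ according to the invariant lines and planes. A line contributes a non negative amount to $\langle h_sf,h_tf\rangle$, since $h_s$ and $h_t$ act on it by $0$ or $1$. A plane contributes at least $-\lambda_{st}$ times the product of the norms of the corresponding components of $h_sf$ and $h_tf$. By Cauchy--Schwarz,
\begin{equation}\label{eq:pair}
\langle h_sf,h_tf\rangle\geq-\lambda_{st}\|h_sf\|\,\|h_tf\|.
\end{equation}
With $x_s=\|h_sf\|$, this gives $\|Lf\|^2\geq x^TCx\geq\kappa\sum_sx_s^2$.

Put $\mathcal E(f)=\sum_s\|h_sf\|^2$ and $f'=f-\frac1nLf$. Then
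\[\mathcal E(f')=\mathcal E(f)-\frac2n\|Lf\|^2+\frac1{n^2}\sum_s\|h_sLf\|^2\leq\mathcal E(f)-\frac1n\|Lf\|^2\leq\Big(1-\frac\kappa n\Big)\mathcal E(f),\]
and $\|f'-f\|^2\leq\mathcal E(f)$. If $\kappa>0$, the iterates of $f\mapsto f'$ converge to an equivariant map with $\mathcal E=0$. It is constant on every panel, hence constant, and its value is a fixed point.
\end{proof}

\section{The reflection module and its applications}\label{sec:refl}
Equality in \eqref{eq:pair} for all $s\neq t$ means that the unit vectors $h_sf/\|h_sf\|$ have Gram matrix $C$. We take this as a definition, which makes sense whatever the signature of $C$. For finite $W$ the result is the reflection representation of Curtis, Iwahori and Kilmoyer \cite{CIK}.

\begin{definition}
A \emph{reflection module} is a finite dimensional real space $V$, with a symmetric form and vectors $(\alpha_s)_{s\in S}$ such that $\langle\alpha_s,\alpha_t\rangle=C_{st}$, equipped with the operators
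\[t_sv=v-\Big(1+\frac1{q_s}\Big)\langle\alpha_s,v\rangle\alpha_s.\]
Equivalently, $h_sv=\langle\alpha_s,v\rangle\alpha_s$.
\end{definition}

\begin{prop}\label{prop:refl}
A reflection module $V$ is a Hecke module, and $\ind\cF(\Delta,V)=\ind V$.
\end{prop}
\begin{proof}
The operator $t_s$ is self adjoint. It acts by $-1/q_s$ on $\alpha_s$ and by $1$ on $\alpha_s^\perp$, so \eqref{eq:quad} holds.

For $s\neq t$ the span $U$ of $\alpha_s,\alpha_t$ is positive definite, so $V=U\oplus U^\perp$, and $t_s,t_t$ are trivial on $U^\perp$. If $m_{st}=2$ then $\alpha_s\perp\alpha_t$ and the two operators commute. Otherwise, take the invariant plane of $\ell^2(R)$ which defines $\lambda_{st}$. The images of $h_s,h_t$ in it are spanned by unit vectors, whose signs we may choose so that their product is $-\lambda_{st}$. Sending them to $\alpha_s,\alpha_t$ identifies this plane with $U$, compatibly with $h_s$ and $h_t$. The braid relation holds on $\ell^2(R)$, hence on $U$, and hence on $V$.

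For spherical $J$, the span $V'$ of $(\alpha_s)_{s\in J}$ is positive definite by Lemma \ref{lem:compare}. So Lemma \ref{lem:local} applies with $V''=(V')^\perp$, and the form has index $\ind V$ on every link. Now use Lemma \ref{lem:buildingGL} and Theorem \ref{thm:index}.
\end{proof}

A form of index one defines a real hyperbolic space. The second part of the next theorem thus comes from an equivariant map of the building to such a space. For trees, maps of this kind were studied by Burger, Iozzi and Monod \cite{BIM}.

We use two standard facts. First, property (T) implies that every continuous affine isometric action on a Hilbert space has a fixed point, or equivalently that every continuous function conditionally of negative type is bounded. For $\sigma$-compact locally compact groups the converse holds too \cite[Sections 2.10 and 2.12]{BHV}. Second, the distance of a real hyperbolic space is a kernel conditionally of negative type \cite{FH}.

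\begin{thm}\label{thm:main}
Let $\Delta$ be a thick, $2$-spherical, locally finite regular building, and let $\kappa$ be the least eigenvalue of its cosine matrix $C$.
\begin{enumerate}
\item Suppose that $\kappa>0$. Then every closed unimodular $G\leq\Aut(\Delta)$ with finitely many orbits of chambers has property (T). For every unitary representation of $G$, the non zero spectrum of $L$ on equivariant maps lies in $[\kappa,n]$, and for some representation $\kappa$ is an eigenvalue.
\item Suppose that $\kappa\leq0$, and that $C$ has at most one negative eigenvalue, counted with multiplicity. Let $G$ be a topological group, possibly discrete, acting on $\Delta$ with open stabilizers and finitely many orbits of chambers. Then $G$ does not have property (T).
\end{enumerate}
\end{thm}
\begin{proof}
Let $V_0$ be the reflection module with basis $(\alpha_s)_{s\in S}$. In this basis both the form and the operator $L$ have matrix $C$. Let $z=\sum_sz_s\alpha_s$ satisfy $Lz=\kappa z$ and $\sum_sz_s^2=1$. Then $\langle z,z\rangle=\kappa$.

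For the first item, Proposition \ref{prop:garland} gives property (T). For linear actions it gives $L^2\geq\kappa L$, while $0\leq L\leq n$, and this is the claim on the spectrum. Since $\kappa>0$, the module $V_0$ is unitary. By Corollary \ref{cor:BM} and Lemma \ref{lem:average}, $\varphi_z$ is a non zero equivariant map to $\widehat{V_0}$ with $L\varphi_z=\kappa\varphi_z$.

For the second item we construct a reflection module $V$ of index one, and $v\in V$ with $\langle v,v\rangle=-1$, such that for a fixed chamber $c_0$ the function
\[F(d)=-\langle[c_0,v],[d,v]\rangle\]
is unbounded. Note that $F(c_0)=1$. Let $M=1-\frac1nL$. As $M$ is a Markov operator, it suffices to show that $(M^jF)(c_0)\to\infty$.

If $\kappa<0$, take $V=V_0$ and $v=z/\sqrt{|\kappa|}$. By Lemma \ref{lem:average}, $MF=(1+\frac{|\kappa|}n)F$, as needed.

If $\kappa=0$, then $V_0$ is positive semidefinite and $z$ is orthogonal to it, so $t_wz=z$ for all $w$. Take $V=V_0\oplus\R\omega$, with $\langle\omega,\omega\rangle=0$ and $\langle\omega,\alpha_s\rangle=z_s$, and put $v=\omega-z/2$. Then
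\[\langle v,v\rangle=-1,\qquad\langle v,z\rangle=1,\qquad Lv=z.\]
The index of $V$ is one, since $V_0$ is a hyperplane in it. By Lemma \ref{lem:average}, $(LF)(d)=-\langle v,t_{\delta(c_0,d)}z\rangle=-1$. So $MF=F+\frac1n$, as needed.

In both cases $\cF(\Delta,V)$ has index one, by Proposition \ref{prop:refl}. Hence the span of finitely many vectors $[c,v]$, modulo its radical, is a Lorentzian space. In it they span negative lines, which are points of a real hyperbolic space. The distances $\rho(c,d)$ between these points are given by
\[\cosh\rho(c,d)=|\langle[c,v],[d,v]\rangle|.\]
So $\rho$ is an $\Aut(\Delta)$-invariant pseudometric on $\Delta$, and it is conditionally of negative type. It is unbounded because $F$ is. As there are finitely many orbits, it is unbounded on the orbit of $c_0$. Therefore $\gamma\mapsto\rho(c_0,\gamma c_0)$ is an unbounded, locally constant function on $G$ which is conditionally of negative type.
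\end{proof}

The next lemma gives cases in which the two items cover all possibilities. Recall that $(W,S)$ has \emph{hyperbolic type} if its diagram is connected, neither spherical nor affine, and each proper connected subdiagram is spherical or affine.

\begin{lemma}
If $(W,S)$ has hyperbolic type, or if $n\leq5$, then $C$ has at most one negative eigenvalue.
\end{lemma}
\begin{proof}
In hyperbolic type $C$ is positive semidefinite on a coordinate hyperplane, by Lemma \ref{lem:compare}.

Now suppose that $C$ has two negative eigenvalues. We find two disjoint sets $J$ for which $C_J$ is not positive semidefinite. Each has at least three elements, so $n\geq6$. This is clear if the two eigenvalues come from different components, so assume that the diagram is connected. By Perron--Frobenius, an eigenvector $y$ of the second least eigenvalue has entries of both signs. Write $y=y^+-y^-$, where $y^\pm\geq0$ have disjoint supports. If $y_s>0$, then $(Cy^+)_s=(Cy)_s+(Cy^-)_s<0$. So $(y^+)^TCy^+<0$, and the same holds for $y^-$.
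\end{proof}

\begin{ex}
Let $n=3$, with link eigenvalues $\lambda_1,\lambda_2,\lambda_3$. A discrete group acting properly and cocompactly on $\Delta$ has property (T) if and only if $\det C>0$, that is,
\[\lambda_1^2+\lambda_2^2+\lambda_3^2+2\lambda_1\lambda_2\lambda_3<1.\]
So on buildings the sufficient condition of \cite{EJ} is also necessary. If all three links are generalized quadrangles of order $(q,q)$, the condition is $q\geq6$.
\end{ex}

\section{Kac--Moody groups and trickling down}\label{sec:KM}
Let $\Lambda$ be the split Kac--Moody group over $\F_q$ of an $n\times n$ generalized Cartan matrix $(a_{st})$, as defined by Tits \cite{T}. It is $2$-spherical if $a_{st}a_{ts}\leq3$ for all $s\neq t$, and simply laced if $a_{st}a_{ts}\leq1$. The values $0,1,2,3$ of this product correspond to $m_{st}=2,3,4,6$. The group acts chamber transitively on each of two buildings $\Delta_\pm$, with all $q_s=q$. By \eqref{eq:lambda},
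\[\lambda_{st}=\frac{\sqrt{a_{st}a_{ts}\,q}}{q+1}.\]
The \emph{complete} groups $G_\pm$ are the closures of its images in $\Aut(\Delta_\pm)$. They are generated by the compact stabilizers of panels, so they are unimodular.

We use the following theorem of R\'emy \cite{R} and Carbone--Garland \cite{CG}. If $\sum_{w\in W}q^{-\ell(w)}<\infty$, then modulo finite kernels $\Lambda$ is a lattice in $G_+\times G_-$, and its positive unipotent subgroup $U_+$ is a lattice in $G_-$. The series converges when $q\geq n$, since at most $n(n-1)^{l-1}$ elements have length $l$. Recall also that a lattice has property (T) if and only if the ambient group does \cite[Theorem 1.7.1]{BHV}.

\subsection{The optimal bound in terms of the rank}
\begin{thm}\label{thm:KM}
Let $n\geq4$ and $a\in\{1,2,3\}$.
\begin{enumerate}
\item If $a_{st}a_{ts}\leq a$ for all $s\neq t$ and $q\geq a(n-1)^2-2$, then $\Lambda$ and $G_\pm$ have property (T).
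\item If $a_{st}a_{ts}=a$ for all $s\neq t$ and $q<a(n-1)^2-2$, then none of $\Lambda$, $G_+$, $G_-$ has property (T).
\end{enumerate}
\end{thm}
\begin{proof}
Put $\lambda=\sqrt{aq}/(q+1)$. The inequality $(n-1)\lambda<1$ is equivalent to $a(n-1)^2<q+2+\frac1q$, and so to $q\geq a(n-1)^2-2$.

In the first case $\kappa\geq1-(n-1)\lambda>0$, and $G_\pm$ have property (T) by Theorem \ref{thm:main}. Since $q\geq(n-1)^2-2\geq n$, the lattice $\Lambda$ has it too. In the second case the eigenvalues of $C$ are $1-(n-1)\lambda\leq0$, once, and $1+\lambda$. The second item of Theorem \ref{thm:main} applies to all three groups.
\end{proof}

The \emph{Kac--Moody--Steinberg group} of the complete graph on $n$ vertices is generated by $n$ copies of $(\F_q,+)$, each two subject to the relations of the two simple root groups in the Heisenberg group over $\F_q$. It has property (T) if $q>(n-1)^2$ \cite{EJ}. This is optimal up to an additive constant.

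\begin{cor}
If $4\leq q\leq(n-1)^2-3$, this group does not have property (T).
\end{cor}
\begin{proof}
If $n>q$, kill all but $q$ of the generating subgroups. As $q\leq(q-1)^2-3$, we may thus assume that $4\leq n\leq q$. Let $\Lambda$ be the simply laced Kac--Moody group of the complete graph. Its subgroup $U_+$ is generated by the simple root groups \cite{AM}, so it is a quotient of our group. It is a lattice in $G_-$, which lacks property (T) by Theorem \ref{thm:KM}.
\end{proof}

\subsection{The critical value of trickling down}
Fix $q$, a $2$-spherical Dynkin diagram $\Gamma$ and a vertex $v_0$ of it. Let $\Gamma_k$ be obtained by attaching a simply laced path $v_0,v_1,\ldots,v_k$. In the building of $\Gamma_k$, a residue of type $\{v_1,\ldots,v_k\}$ consists of the maximal chains of the Grassmannian poset of $\F_q^{k+1}$. Accordingly, the effect of lengthening the path is described by the trickling down map of \cite{KT},
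\[T(\mu)=\frac{\mu}{q(1-\mu)}.\]

\begin{thm}\label{thm:tail}
Suppose that the cosine matrix $C(\Gamma)$ is positive definite, and put
\[\mu_0=1-\frac{q+1}{q}\cdot\frac{\det C(\Gamma)}{\det C(\Gamma\setminus v_0)}.\]
The complete Kac--Moody group of $\Gamma_k$ over $\F_q$ has property (T) if and only if $\mu_0,T(\mu_0),\ldots,T^k(\mu_0)$ are all less than $1$. In particular, it has property (T) for every $k$ if $\mu_0\leq\frac{q-1}q$, and for only finitely many $k$ if $\mu_0>\frac{q-1}q$.
\end{thm}
\begin{proof}
For $k\geq1$, deleting $v_1$ leaves $\Gamma$ and a spherical path, on which $C(\Gamma_k)$ is positive definite. So there is at most one negative eigenvalue. By Theorem \ref{thm:main}, property (T) holds if and only if $C(\Gamma_k)$ is positive definite.

Put $D_j=\det C(\Gamma_j)$ and $D_{-1}=\det C(\Gamma\setminus v_0)$. By Sylvester's criterion the condition is $D_1,\ldots,D_k>0$. Expanding along $v_j$ gives
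\[D_j=D_{j-1}-\frac q{(q+1)^2}D_{j-2}.\]
As long as the earlier determinants are positive, define $\mu_j$ by $D_j/D_{j-1}=\frac q{q+1}(1-\mu_j)$. Then $D_j>0$ means $\mu_j<1$, and the recursion reads
\[\frac q{q+1}(1-\mu_j)=1-\frac1{(q+1)(1-\mu_{j-1})},\]
which is $\mu_j=T(\mu_{j-1})$. This proves the first claim.

The map $T$ is increasing on $(-\infty,1)$ and fixes $\frac{q-1}q$, so it preserves $(-\infty,\frac{q-1}q]$. If $\mu_0>\frac{q-1}q$, then $\frac q{q-1}-\frac1{\mu_j}$ is positive and is multiplied by $q$ at each step. So the $\mu_j$ cannot all remain below $1$.
\end{proof}

\begin{ex}
Consider a simply laced tree made of $r$ paths attached to a central vertex. Deleting the center leaves a spherical diagram, so Theorem \ref{thm:main} decides property (T). Eliminating the paths as above, we find that it holds exactly when
\[\sum_{i=1}^r\frac1{1-T^{l_i-1}(-1/q)}<q+1,\]
where $l_i$ is the number of vertices of the $i$th path. The iterates $T^l(-1/q)$ increase to the attractive fixed point $0$. Hence the complete group has property (T) for all lengths if $r\leq q+1$, and loses it for long paths if $r\geq q+2$.
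\end{ex}

\begin{thebibliography}{BHV}
\bibitem[AB]{AB} P. Abramenko and K. S. Brown, \emph{Buildings: Theory and Applications}, Springer, 2008.
\bibitem[AM]{AM} P. Abramenko and B. M\"uhlherr, Pr\'esentations de certaines $BN$-paires jumel\'ees comme sommes amalgam\'ees, \emph{C. R. Acad. Sci. Paris} 325 (1997).
\bibitem[BM1]{BM1} D. Barbasch and A. Moy, A unitarity criterion for $p$-adic groups, \emph{Invent. Math.} 98 (1989).
\bibitem[BM2]{BM2} D. Barbasch and A. Moy, Reduction to real infinitesimal character in affine Hecke algebras, \emph{J. Amer. Math. Soc.} 6 (1993).
\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.
\bibitem[BeS]{BeS} M. Bestvina and G. Savin, Bounded contractions for affine buildings, \emph{Proc. Amer. Math. Soc.} 148 (2020).
\bibitem[Bo]{Bo} M. Bo\.zejko, Positive-definite kernels, length functions on groups and a noncommutative von Neumann inequality, \emph{Studia Math.} 95 (1989).
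\bibitem[BS]{BS} M. Bo\.zejko and R. Speicher, Completely positive maps on Coxeter groups, deformed commutation relations, and operator spaces, \emph{Math. Ann.} 300 (1994).
\bibitem[BIM]{BIM} M. Burger, A. Iozzi and N. Monod, Equivariant embeddings of trees into hyperbolic spaces, \emph{Int. Math. Res. Not.} (2005).
\bibitem[CR]{CR} P.-E. Caprace and B. R\'emy, Simplicity and superrigidity of twin building lattices, \emph{Invent. Math.} 176 (2009).
\bibitem[CG]{CG} L. Carbone and H. Garland, Existence of lattices in Kac--Moody groups over finite fields, \emph{Commun. Contemp. Math.} 5 (2003).
\bibitem[Ca]{Ca} W. Casselman, On a $p$-adic vanishing theorem of Garland, \emph{Bull. Amer. Math. Soc.} 80 (1974).
\bibitem[Ci]{Ci} D. Ciubotaru, Types and unitary representations of reductive $p$-adic groups, \emph{Invent. Math.} 213 (2018).
\bibitem[CIK]{CIK} C. W. Curtis, N. Iwahori and R. Kilmoyer, Hecke algebras and characters of parabolic type of finite groups with $(B,N)$-pairs, \emph{Publ. Math. IH\'ES} 40 (1971).
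\bibitem[D]{D} M. W. Davis, \emph{The Geometry and Topology of Coxeter Groups}, Princeton University Press, 2008.
\bibitem[DJ]{DJ} J. Dymara and T. Januszkiewicz, Cohomology of buildings and their automorphism groups, \emph{Invent. Math.} 150 (2002).
\bibitem[EJ]{EJ} M. Ershov and A. Jaikin-Zapirain, Property (T) for noncommutative universal lattices, \emph{Invent. Math.} 179 (2010).
\bibitem[FH]{FH} J. Faraut and K. Harzallah, Distances hilbertiennes invariantes sur un espace homog\`ene, \emph{Ann. Inst. Fourier} 24 (1974).
\bibitem[G]{G} H. Garland, $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups, \emph{Ann. of Math.} 97 (1973).
\bibitem[GO]{GO} Z. Grinbaum-Reizes and I. Oppenheim, Curvature criterion for vanishing of group cohomology, \emph{Groups Geom. Dyn.} 16 (2022).
\bibitem[K]{K} M. Kassabov, Subspace arrangements and property T, \emph{Groups Geom. Dyn.} 5 (2011).
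\bibitem[KT]{KT} T. Kaufman and R. J. Tessler, Garland's technique for posets and high dimensional Grassmannian expanders, arXiv preprint, 2021.
\bibitem[KS]{KS} R. Kilmoyer and L. Solomon, On the theorem of Feit--Higman, \emph{J. Combin. Theory Ser. A} 15 (1973).
\bibitem[Ma]{Ma} B. Marchionna, Higher properties T and finiteness properties for twin building lattices, arXiv:2611.10101.
\bibitem[O]{O} I. Oppenheim, Local spectral expansion approach to high dimensional expanders I: descent of spectral gaps, \emph{Discrete Comput. Geom.} 59 (2018).
\bibitem[R]{R} B. R\'emy, Construction de r\'eseaux en th\'eorie de Kac--Moody, \emph{C. R. Acad. Sci. Paris} 329 (1999).
\bibitem[Sw]{Sw} J. \'Swi\c{a}tkowski, A class of automorphism groups of polygonal complexes, \emph{Q. J. Math.} 52 (2001).
\bibitem[T]{T} J. Tits, Uniqueness and presentation of Kac--Moody groups over fields, \emph{J. Algebra} 105 (1987).
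\end{thebibliography}

\end{document}
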